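\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}
\newtheorem*{con}{Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\cW}{\mathcal{W}}

\title{The $C^1$-density of stable exponential mixing\\ under domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conservative diffeomorphism is stably exponentially mixing if H\"older observables have exponentially decaying correlations for all $C^1$-nearby conservative diffeomorphisms of class $C^r$, $r>1$. This property forces a dominated splitting. We prove that it is $C^1$-dense among all conservative diffeomorphisms with a dominated splitting. No bundle is assumed to be uniformly expanded or contracted.
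\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\geq 3$ carrying a normalized smooth volume $\mu$, and $\Diff^r_\mu(M)$ is the group of $C^r$ diffeomorphisms preserving $\mu$. Its elements are called {\em conservative}.

A non-trivial continuous $Df$-invariant splitting $TM=E\oplus F$ is {\em dominated} if, for some $N\geq1$,
$$\|Df^N|_{E(x)}\|<m(Df^N|_{F(x)})\quad\text{for all }x\in M,$$
where $m(L)=\min_{\|v\|=1}\|Lv\|$. The maps in $\Diff^r_\mu(M)$ having such a splitting form a $C^1$-open set $\DS^r_\mu(M)$.

A conservative map $f$ is {\em exponentially mixing} if for every $\beta\in(0,1]$ there are $C,c>0$ such that
$$\Big|\int\varphi\cdot\psi\circ f^n\,d\mu-\int\varphi\, d\mu\int\psi\, d\mu\Big|\leq Ce^{-cn}\|\varphi\|_\beta\|\psi\|_\beta$$
for all $\beta$-H\"older functions $\varphi,\psi$ and all $n\geq0$. For $r>1$, we call $f\in\Diff^r_\mu(M)$ {\em stably exponentially mixing} if all maps of $\Diff^r_\mu(M)$ in some $C^1$ neighborhood of $f$ are exponentially mixing. The constants may depend on the map.

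We shall prove the following.

\begin{thma}
Let $1<r\leq\infty$. The set $\DS^r_\mu(M)$ has a $C^1$-open and $C^1$-dense subset all of whose elements are exponentially mixing. For these maps, H\"older observables also satisfy the large deviation property and the almost sure invariance principle, and hence the central limit theorem.
\end{thma}

Already stable ergodicity implies domination (\cite{BDP,AM}, see \cite{BFP}). So the hypothesis cannot be weakened, and we obtain a characterization.

\begin{corb}
Let $1<r\leq\infty$. A map in $\Diff^r_\mu(M)$ is a $C^1$-limit of stably exponentially mixing maps if and only if it is a $C^1$-limit of maps with a dominated splitting.
\end{corb}

Exponential mixing of Anosov diffeomorphisms is due to Sinai, Ruelle and Bowen (\cite{Bo}). It was extended to partially hyperbolic systems with mostly contracting or mostly expanding center (e.g.\ \cite{Do,AL}). By a theorem of J.~Yang (\cite{Ya}), the second class contains the accessible conservative systems with one-dimensional center and positive center exponent. M.~Tsujii and Z.~Zhang (\cite{TZ}) recently treated smooth perturbations of time-one maps of generic conservative Anosov flows in dimension three. For the general partially hyperbolic case, J.~DeWitt and D.~Dolgopyat proposed (\cite[Conjecture 1.9]{DD}):

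\begin{con}
The exponentially mixing systems contain an open and dense subset of the conservative partially hyperbolic diffeomorphisms.
\end{con}

Without partial hyperbolicity, attention has centered on ergodicity (\cite{Ta,Ob,NH}). A.~Avila, S.~Crovisier and A.~Wilkinson proved that stable ergodicity is $C^1$-dense among conservative partially hyperbolic maps, and conjectured that domination is enough (\cite{ACW2}). Theorem A answers the corresponding question on the rate of mixing. It contains their conjecture and the $C^1$ form of the one above. It says nothing about $C^r$-density.

Our starting point is the scheme used by Y.~Zhou in \cite{Zh}, which builds on \cite{HHTU}. By domination, a typical orbit is hyperbolic along at least one of the two bundles. One then needs a robust reason for its invariant manifold to cross that of a fixed periodic orbit. In \cite{Zh} the reason is accessibility together with a chain of blenders, and both rely on strong foliations. We obtain the crossing from a random perturbation (Lemma \ref{lem:random}) and a selection argument (Lemma \ref{lem:cross}). We then apply the scheme not only to $\mu$, but to limits of measures which almost satisfy Pesin's entropy formula. The dichotomy between the two bundles prevents such measures from losing hyperbolicity (Lemma \ref{lem:tight}). This is the strong positive recurrence of J.~Buzzi, S.~Crovisier and O.~Sarig (\cite{BCS2}), whose theorem gives the statistical properties.

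Several steps have earlier models. Lemma \ref{lem:random} was suggested by Marstrand's theorem that a null set cannot contain a translate of every curve (\cite{Ma}); for one-dimensional center, minimality of strong foliations is studied in \cite{CP}. Lemma \ref{lem:cross} is in the spirit of Liao's selecting lemma (\cite{We}). Lemma \ref{lem:gibbs} makes a computation of \cite[Section 6]{LY} quantitative by Pinsker's inequality, as in \cite{Ru}, with partitions chosen uniformly as in \cite{Ya}. The splitting of a limit measure into a hyperbolic and a neutral part comes from \cite{BCS1}. Strong positive recurrence of the geometric potential is verified for a different class of maps in \cite{COSY}.

\section{Preliminaries}

We begin with the results which will be quoted.

\begin{lem}\label{lem:avila}
{\em(\cite{Av})} $\Diff^\infty_\mu(M)$ is dense in $\Diff^1_\mu(M)$.
\end{lem}

The {\em index} of a hyperbolic periodic orbit is its stable dimension.

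\begin{lem}\label{lem:generic}
Every $f$ in a residual subset $\mathcal R_0$ of $\DS^1_\mu(M)$ has the following properties.

(1) {\em(\cite[Theorem B]{ACW1})} $\mu$ is ergodic, and there is a dominated splitting $E\oplus F$ such that its Lyapunov exponents are negative along $E$ and positive along $F$.

(2) Hyperbolic periodic orbits of index $\dim E$ exist {\em(\cite{Cr})}, any two of them are homoclinically related {\em(\cite{BC})}, and their periods have greatest common divisor $1$ {\em(\cite{AC})}.
\end{lem}

In the next three lemmas $g$ is a $C^r$ diffeomorphism with $r>1$, and $W^s(x)$, $W^u(x)$ are the Pesin manifolds of a regular point $x$. For a hyperbolic periodic orbit $O$, put
$$\Lambda^u(O)=\{x:W^u(x)\pitchfork W^s(O)\neq\emptyset\},\quad \Lambda^s(O)=\{x:W^s(x)\pitchfork W^u(O)\neq\emptyset\}.$$

\begin{lem}\label{lem:hhtu}
{\em(\cite[Theorem A]{HHTU})} If $g$ is conservative and both sets have positive volume, then they agree mod $0$ and form a hyperbolic ergodic component of $\mu$.
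\end{lem}

\begin{lem}\label{lem:LY}
{\em(\cite{LY}, and \cite{Br} for $r<2$)} Let $\nu$ be ergodic and let $\xi$ be a measurable partition such that $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^u(x)$ for $\nu$-a.e.\ $x$. If the partitions $g^{-n}\xi$ increase to the partition into points, then $h_\nu(g)=H_\nu(g^{-1}\xi\,|\,\xi)$.
\end{lem}

The {\em Borel homoclinic class} $X$ of $O$ (\cite{BCS2}) is an invariant Borel set carrying exactly the ergodic hyperbolic measures homoclinically related to $O$. These have the same stable dimension as $O$. The {\em period} of $X$ is the greatest common divisor of the periods of its periodic orbits. A set $\Gamma$ is a {\em $(\chi,\epsilon)$-Pesin block} if there are a splitting $E^s\oplus E^u$ along its orbits and a constant $C$ with
$$\|Dg^k|_{E^s(g^nx)}\|,\ \|Dg^{-k}|_{E^u(g^nx)}\|\leq Ce^{-\chi k+\epsilon|n|}\qquad(x\in\Gamma,\ n\in\mathbb Z,\ k\geq0).$$

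\begin{lem}\label{lem:BCS}
{\em(\cite[Section 1.6]{BCS2})} Let $X$ have period $1$, let $\phi$ be H\"older, and let $p_X$ be the supremum of $h_\nu(g)+\int\phi\,d\nu$ over invariant probabilities on $X$. Suppose that there is $\chi>0$ with the following property: for each $\epsilon>0$ there are a Borel $(\chi,\epsilon)$-Pesin block $\Gamma$ and $c>0$ such that $\nu(\Gamma)>c$ for every ergodic $\nu$ on $X$ with $h_\nu(g)+\int\phi\,d\nu>p_X-c$.

Then exactly one measure on $X$ attains $p_X$. With respect to it, H\"older observables have exponential decay of correlations and satisfy the large deviation property and the almost sure invariance principle.
\end{lem}

A dominated splitting $E\oplus F$ persists under $C^1$ perturbations and varies continuously. It is H\"older if the map is $C^r$, $r>1$. For small $\delta$, a {\em $\delta$-disk centered at $x$} is a connected $C^1$ submanifold through $x$ with tangent spaces $F$, properly embedded in the open ball $B(x,\delta)$. It is a graph over a domain of $F(x)$, so by Arzel\`a--Ascoli the $\delta$-disks form a compact space for local $C^1$ convergence. If $O$ has index $\dim E$, then $W^s(O)$ is tangent to $E$. Its intersections with such disks are therefore transverse.

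Now let $f\in\mathcal R_0$, with the splitting of Lemma \ref{lem:generic}. For large $N$, the functions $\frac1N\log m(Df^N|_F)$ and $-\frac1N\log\|Df^N|_E\|$ have positive sum and positive integrals. Choose $\chi>0$ and smooth functions $a,b$ such that $a+3\chi$ and $b+3\chi$ lie strictly below these two functions respectively, and
\begin{equation}\label{eq:ab}
a+b>0,\qquad\int a\,d\mu>0,\qquad\int b\,d\mu>0.
\end{equation}
Let $S_k$ denote Birkhoff sums for the map under consideration. Cut an orbit into blocks of length $N$ and average over the $N$ possible offsets. For all $g$ in a $C^1$ neighborhood $\mathcal U$ of $f$ and all $k\geq 0$, this gives
\begin{equation}\label{eq:rates}
m(Dg^k|_{F(x)})\geq C^{-1}e^{S_ka(x)+3\chi k},\qquad\|Dg^k|_{E(x)}\|\leq Ce^{-S_kb(x)-3\chi k}.
\end{equation}
Up to the value of $C$, these conditions are symmetric under exchanging $(g,F,a)$ with $(g^{-1},E,b)$. So each statement below has a {\em dual}.

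We call $n$ a {\em hyperbolic time} for $y$ if $S_ka(g^{n-k}y)\geq-1-\chi k$ for $0\leq k\leq n$. Record times of the sequence $S_na(y)+\chi n$ are hyperbolic. Hence there are infinitely many when this sequence is unbounded above.

\begin{lem}\label{lem:growth}
{\em(cf.\ \cite{ABV})} There are $\delta_0,C_0>0$, and an integer $n(\delta)$ for each small $\delta$, with the following property. Let $g\in\mathcal U$, let $D$ be a $\delta$-disk centered at $y$, and let $n\geq n(\delta)$ be a hyperbolic time for $y$. Then $g^nD$ contains the closure of a $\delta_0$-disk $D'$ centered at $g^ny$, and $\operatorname{diam}g^{-k}D'\leq C_0e^{-\chi k}$ for $0\leq k\leq n$.
\end{lem}

\begin{proof}
Take a curve in $g^nD$ starting at $g^ny$, of length at most $3\delta_0$. By induction on $k$, its $k$-th preimage has length at most $C\delta_0e^{-\chi k}$. Indeed, for small $\delta_0$ the earlier bounds show that $S_ka$ varies by at most $1$ on this preimage, and (\ref{eq:rates}) applies. For large $n$, the $n$-th preimage stays away from the boundary of $D$.
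\end{proof}

For $g\in\mathcal U$, fix a plaque family $\cW^F(x)$ (\cite[Theorem 5.5]{HPS}). This is a continuous family of small embedded closed $C^1$ disks, tangent to $F(x)$ at $x$, such that $g^{\pm1}$ maps $\cW^F_{\delta_1}(x)$ into $\cW^F(g^{\pm1}x)$ for some $\delta_1>0$. Here $\cW^F_\delta(x)=\cW^F(x)\cap B(x,\delta)$. Define
$$A^F(x)=\sup_{k\geq0}\big(-S_ka(g^{-k}x)\big)\in[0,\infty].$$
This function is lower semicontinuous and satisfies
\begin{equation}\label{eq:debt}
A^F(gx)=\max\{0,A^F(x)-a(x)\}.
\end{equation}
In particular it changes by at most $\|a\|=\sup|a|$ in one step. The dual objects are $\cW^E$ and $A^E$.

\begin{lem}\label{lem:plaque}
For small $\delta_1$ there is $C_1$ with the following property. If $y\in\cW^F(x)$ and $d(g^{-j}x,g^{-j}y)<\delta_1$ for $0\leq j<k$, then $g^{-k}y\in\cW^F(g^{-k}x)$ and
$$d(g^{-k}x,g^{-k}y)\leq C_1e^{-S_ka(g^{-k}x)-\chi k}d(x,y).$$
If $A^F(x)\leq R$ and $\delta<\delta_1e^{-R}/C_1$, then $\cW^F_\delta(x)$ is tangent to $F$ and its $k$-th preimage lies in $B(g^{-k}x,C_1\delta e^{R-\chi k})$ for all $k\geq 0$.
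\end{lem}

\begin{proof}
Fix a large $N'$. If $\delta_1$ is small, $g^{-N'}$ multiplies distances from $z$ to points of $\cW^F_{\delta_1}(z)$ by at most $2\|Dg^{-N'}|_{F(z)}\|$. With (\ref{eq:rates}) this gives the inequality, and the inclusion follows by induction. The tangent spaces of $\cW^F_\delta(x)$ stay in a narrow cone around $F$ under all backward iterates, so they equal $F$.
\end{proof}

\section{Proof of Theorem A}

The only perturbation in the proof is made in the first lemma. A non-empty compact invariant set $K$ is an {\em expanding lamination} if $F$ is uniformly expanded over $K$ and, for some $\delta>0$, each point of $K$ is the center of a $\delta$-disk contained in $K$. These disks lie in the strong unstable manifolds tangent to $F$. So $K$ is a union of such manifolds, which we call its {\em leaves}.

\begin{lem}\label{lem:random}
There is a residual set $\mathcal R_1\subset\DS^1_\mu(M)$ such that, for every $f\in\mathcal R_1$ and every dominated splitting of $f$, neither $f$ nor $f^{-1}$ has an expanding lamination different from $M$.
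\end{lem}

\begin{proof}
Fix integers $u,N$ and a finite union $Q\neq M$ of closed balls from a countable basis. Consider the open set of maps $f$ having a dominated splitting with $\dim F=u$ and $m(Df^N|_F)>2$ on $Q$. Every expanding lamination other than $M$ lies in such a $Q$. Within this open set, having an expanding lamination inside $Q$ is a closed condition, as one sees by taking Hausdorff limits. By Lemma \ref{lem:avila}, it suffices to approximate each $C^\infty$ map $f$ of this open set by maps with no expanding lamination inside $Q$.

Use the metric $\sum_{j=0}^{N-1}\|Df^jv\|^2$. There are then $0<\lambda<\lambda'$ such that $m(Dg|_F)>e^\lambda$ on $Q$ and $\|Dg^{\pm1}\|<e^{\lambda'}$, for all $g$ near $f$. Let $\rho>0$ be small and put
$$\kappa=\frac{\lambda}{2\lambda'},\qquad\varepsilon=\rho^{1+\kappa/4},\qquad\tau=\rho^{1+\kappa/2},\qquad\gamma=\rho^{1+3\kappa/4},$$
$$\delta=\rho^{k_1},\qquad T=\lceil k_2\log(1/\rho)\rceil .$$
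The large constants $k_1$, $k_2$, and later $k_3$, are chosen in this order, and $\rho$ is chosen last. The letters $C,c$ denote positive constants independent of $\rho$ and of the random parameter $\omega$ below.

\medskip
{\em Step 1: a random perturbation.}
Fix a finite atlas in which $\mu$ is Lebesgue measure, and a maximal $\rho$-separated set $\{z_i\}_{i\in I}$. By rescaling compactly supported divergence-free vector fields, we get conservative diffeomorphisms $h_{i,v}$, for $v\in\mathbb R^d$ with $|v|\leq\varepsilon$, such that in a chart:
\begin{itemize}
\item $h_{i,v}$ is the translation by $v$ on $B(z_i,3\rho)$ and the identity outside $B(z_i,C_2\rho)$;
\item $\|D^j(h_{i,v}-\mathrm{id})\|\leq C(j)|v|\rho^{-j}$ for all $j\geq0$.
\end{itemize}
Let $\omega=(\omega_i)_{i\in I}$ be independent and uniformly distributed in $\{|v|\leq\varepsilon\}$. Compose the $h_{i,\omega_i}$ in a fixed order to get $h_\omega$, and set $g_\omega=h_\omega\circ f$.

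The supports have bounded overlap. Hence $g_\omega\to f$ in $C^1$ as $\rho\to0$, and $g_\omega$ is bounded in $C^{1+\kappa/4}$. The point $g_\omega(x)$ depends only on the coordinates in
$$I(x)=\{i:d(z_i,fx)\leq2C_2\rho\},$$
and $1\leq\#I(x)\leq n_0$ for a constant $n_0$. Fix $C_3\geq2$ such that $I(x)\cap I(y)\neq\emptyset$ implies $d(x,y)\leq C_3\rho$.

Let $p_x$ be the law of $g_\omega(x)$ and let $P\varphi(x)=\int\varphi\,dp_x$. Every $g_\omega$ is conservative, so $\int P\varphi\,d\mu=\int\varphi\,d\mu$. Moreover
\begin{equation}\label{eq:kernel}
c\varepsilon^{-d}\mu|_{B(fx,c\varepsilon)}\leq p_x\leq C\varepsilon^{-d}\mu,\qquad\|p_x-p_{x'}\|\leq C\varepsilon^{-1}d(x,x'),
\end{equation}
where the norm is total variation. To see this, choose $i$ with $d(fx,z_i)\leq\rho$ and freeze the other coordinates. On $B(z_i,2\rho)$ we have $h_\omega(y)=h''(h'(y)+\omega_i)$, with $h',h''$ $C^1$-close to the identity. This gives the two upper bounds. For the lower bound, restrict to the event that the other coordinates in $I(x)$ have norm at most a small multiple of $\varepsilon$. Its probability is bounded below.

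\medskip
{\em Step 2: a Lyapunov function independent of $\omega$.}
Define the mean over the lower half of the distribution by
$$P_-\varphi(x)=\min\Big\{\int\varphi\,dq:\ q\text{ a probability},\ q\leq2p_x\Big\}=P\varphi(x)-\min_{s\in\mathbb R}P|\varphi-s|(x).$$
The last minimum is attained at a median. It is at least $\frac12\iint|\varphi(y)-\varphi(y')|\,dp_xdp_x$. Writing $\bar\varphi=\int\varphi\,d\mu$, we get from (\ref{eq:kernel})
$$\int(P\varphi-P_-\varphi)\,d\mu\geq c\varepsilon^{-d}\iint_{d(y,y')<c\varepsilon}|\varphi(y)-\varphi(y')|\,d\mu\, d\mu\geq c\varepsilon\|\varphi-\bar\varphi\|_{L^1}.$$
The second inequality is the $L^1$ Poincar\'e inequality at scale $\varepsilon$ on the connected manifold $M$. It follows by cutting segments in charts into $O(1/\varepsilon)$ pieces.

Fix a smooth $\zeta:M\to[0,1]$ with $\zeta=1$ on $Q$ and $\bar\zeta<1$. For $\varphi\geq0$, the integral $\int\zeta P_-\varphi\,d\mu$ is at most $\bar\varphi-c\varepsilon\|\varphi-\bar\varphi\|_{L^1}$. It is also at most $\bar\zeta\bar\varphi+\|\varphi-\bar\varphi\|_{L^1}$. Therefore
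$$\int\zeta P_-\varphi\,d\mu\leq(1-2\theta)\bar\varphi,\qquad\text{where }\theta=c\varepsilon .$$

Iterate the monotone operator $\varphi\mapsto1+e^\theta\zeta P_-(P^T\varphi)$, starting from $0$. The integrals of the iterates stay below $C/\varepsilon$. By (\ref{eq:kernel}), the iterates are bounded by $C\varepsilon^{-d-1}$ and are $C\varepsilon^{-d-2}$-Lipschitz. So they converge uniformly to a fixed point $\Psi\geq1$. Put
$$V_j=\log P^j\Psi\qquad(0\leq j\leq T).$$
Then $0\leq V_j\leq\ell:=C\log(1/\rho)$ and $V_j$ is $C\varepsilon^{-d-2}$-Lipschitz, with constants independent of $T$.

For $x\in Q$, let $q$ realize $P_-(e^{V_T})(x)$. Jensen's inequality gives $V_0(x)\geq\theta+\int V_T\,dq$. Setting $\varphi_s=\max\{s-V_T,0\}$, we conclude that
\begin{equation}\label{eq:drift}
V_0\geq\theta+s-2P\varphi_s\quad\text{on }Q,\text{ for every }s\in[0,\ell].
\end{equation}

\medskip
{\em Step 3: concentration.}
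Write $x_t=g_\omega^t(x)$. A probability $\sigma$ is {\em spread at time $t$} for $\omega$ if each of the sets
\begin{equation}\label{eq:spread}
\{x:d(x_t,z)\leq C_3\rho\}\ \ (z\in M),\qquad\{x:d(x_t,x_j)\leq C_3\rho\}\ \ (0\leq j<t)
\end{equation}
has $\sigma$-measure at most $\gamma$.

\begin{claim}\label{cl:conc}
Fix a probability $\sigma$ and $1\leq t\leq2T$. Let $Y$ be a Borel function on $M^{t+2}$ with $|Y|\leq\ell$ and $\int e^{Y(y_0,\dots,y_t,y)}dp_{y_t}(y)\leq1$ for all $y_0,\dots,y_t$. The probability that $\sigma$ is spread at time $t$ and $\int Y(x_0,\dots,x_{t+1})\,d\sigma(x)>\tau$ is at most $\exp(-\rho^{-\kappa/8})$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $J(x)=\bigcup_{j<t}I(x_j)$, and call $x$ {\em fresh} if $I(x_t)\cap J(x)=\emptyset$. If $\sigma$ is spread, the other points contribute at most $t\gamma\ell<\tau/2$ to the integral. Let $Z$ be the contribution of the fresh points.

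Choose an auxiliary random set $I'\subset I$, which contains each index independently with probability $q=1/(2T)$. Call $x$ {\em selected} if $I(x_t)\subset I'$ and $J(x)\cap I'=\emptyset$. Only fresh points can be selected, and a fresh point is selected with probability
$$\pi(x)=q^{\#I(x_t)}(1-q)^{\#J(x)}\geq\pi_0:=cT^{-n_0}.$$
Thus $Z$ is the average over $I'$ of $Z_{I'}=\int_{\text{selected}}Y\pi^{-1}\,d\sigma$.

Fix $I'$ and the coordinates $\omega_i$ with $i\notin I'$. By induction along the orbit, these data determine the set of selected points, and on this set they determine $x_0,\dots,x_t$ and $\pi$. For a selected point, the conditional law of $x_{t+1}$ is $p_{x_t}$.

Group the selected points according to the index set $I(x_t)$. Let $G_{I'}$ be the event that every group has $\sigma$-measure at most $\gamma$. It depends only on the fixed data, and it holds whenever $\sigma$ is spread. Each index set meets boundedly many others. So the groups fall into a bounded number $n_1$ of classes, within each of which the index sets are disjoint.

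Put $\alpha=\pi_0/(n_1\gamma)$. On $G_{I'}$, the contribution of one group to $n_1\alpha Z_{I'}$ is the integral of $Y$ against a measure of mass at most $1$. By Jensen's inequality, its exponential has conditional expectation at most $1$. Groups in the same class contribute independently. H\"older's inequality over the classes then gives $\mathbb E(1_{G_{I'}}e^{\alpha Z_{I'}})\leq1$.

Averaging over $I'$ and using Jensen's inequality again, we get $\mathbb E(1_{\text{spread}}\,e^{\alpha Z})\leq1$. Since $\alpha\tau/2\geq cT^{-n_0}\rho^{-\kappa/4}$, Markov's inequality proves the claim.
\end{proof}

{\em Step 4: measures on leaves.}
Suppose that $g=g_\omega$ has an expanding lamination $K\subset Q$. Let $d_u$ and $B_u$ denote distance and balls in its leaves. There are $\delta_2,\beta\in(0,1)$, independent of $\rho,\omega,K$, such that:
\begin{itemize}
\item[(a)] $d_u\leq e^{\lambda/2}d$ whenever $d_u\leq e^{\lambda'}\delta_2$;
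\item[(b)] if $d_u(y,y')\leq2\delta_2$ and $n\geq0$, the leaf Jacobians of $g^{-n}$ at $y$ and $y'$ have ratio at most $\exp(Cd_u(y,y')^\beta)$;
\item[(c)] in the exponential chart at $x\in K$, the local leaf is a graph over the $c\rho$-ball of $F(x)$, whose $j$-th derivative is bounded by $C(j)\rho^{1-j}$.
\end{itemize}
Item (a) follows from the continuity of $F$, and (b) from the uniform $C^{1+\kappa/4}$ bound. For (c), dilate the metric by $1/\rho$. The maps $g_\omega$ then have uniformly bounded derivatives of each order, and the strong unstable manifold theorem (\cite{HPS}) applies with uniform constants.

For $x\in K$, let $\sigma_x$ be the normalized leaf volume on $B_u(x,\delta)$.

\begin{claim}\label{cl:spread}
For $T\leq t\leq2T$, each of the sets (\ref{eq:spread}), even with $2C_3$ in place of $C_3$, has $\sigma_x$-measure at most $C\rho^{1+\kappa}$.
\end{claim}

\begin{proof}[Proof of Claim]
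Let $n=\lfloor\log(1/\rho)/(2\lambda')\rfloor$, so that $e^{\lambda'n}\leq\rho^{-1/2}$ and $e^{-\lambda n}\leq C\rho^\kappa$. We take $k_2$ so large that $e^{-\lambda(T-n)}\leq\delta$. Let $S$ be the part of the given set in $B_u(x,\delta)$. For $y\in S$, let $y^*$ stand for $z$ or for $g^jy$, according to the type of the set. Then $d(g^{t-i}y,g^{-i}y^*)\leq2C_3\rho e^{\lambda'i}$.

Take $y,y'\in S$ and put $l_i=d_u(g^{t-i}y,g^{t-i}y')$ for $0\leq i\leq n$. For both types we have $d(g^{-i}y^*,g^{-i}y'^*)\leq e^{-\lambda}l_i$. So if $l_i\leq e^{\lambda'}\delta_2$, then (a) gives
$$e^{-\lambda/2}l_i\leq4C_3\rho e^{\lambda'i}+e^{-\lambda}l_i,\qquad\text{whence}\qquad l_i\leq C\rho e^{\lambda'i}\leq\delta_2 .$$
By descending induction, $l_n\leq\delta_2$ implies $l_0\leq C\rho$, and therefore $l_n\leq C\rho^{1+\kappa}$.

Choose a maximal $\delta_2$-separated subset of $g^{t-n}S$ for $d_u$. In the leaf ball of radius $\delta_2$ around each of its points, $g^{t-n}S$ has volume at most $C\rho^{1+\kappa}$. The concentric balls of radius $\delta_2/2$ are disjoint, have volume at least $c$, and are mapped by $g^{n-t}$ into $B_u(x,2\delta)$. The claim now follows from (b).
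\end{proof}

{\em Step 5: the choice of $\omega$.}
For $s\in[0,\ell]$ put $w_s=\min\{1,\varphi_s/\tau\}$, and define
\begin{align*}
Y_{s,T}&=\ell^{-1}\big(\tfrac12P\varphi_s(x_T)-\varphi_s(x_{T+1})\big),\\
Y_{s,t}&=w_s(x_{T+1})\big(V_{2T-t}(x_{t+1})-V_{2T+1-t}(x_t)\big),\qquad T<t\leq2T.
\end{align*}
These functions satisfy the hypotheses of Claim \ref{cl:conc}. For the first, use $e^{-v}\leq1-v/2$ on $[0,1]$. For the others, use $Pe^{V_j}=e^{V_{j+1}}$ and the concavity of $v\mapsto v^w$ for $w\in[0,1]$. As functions of $(x,s)$ they are $\rho^{-C}$-Lipschitz.

Consider the polynomial maps of degree at most $k$ from the unit ball of $\mathbb R^u$ into one of the charts, with bounded coefficients in $\rho^{k_3}\mathbb Z$. Let $\Sigma$ be the set of images of normalized Lebesgue measure under these maps. It is independent of $\omega$ and has at most $\rho^{-C}$ elements.

By (c), Taylor's formula of order $k$ describes $B_u(x,\delta)$ with error $C\delta^{k+1}\rho^{-k}$, which is less than $\rho^{k_3}$ for a large fixed $k$. Hence every $\sigma_x$ can be coupled with some $\sigma\in\Sigma$ so that, outside a set of mass $C\delta/\rho$, coupled points are $C\rho^{k_3}$-close. For large $k_3$ their orbits stay $\rho$-close until time $2T+1$. By Claim \ref{cl:spread}, $\sigma$ is then spread at all times $T\leq t\leq 2T$. Also, replacing $\sigma_x$ by $\sigma$, and $s$ by a nearest point of $\rho^{k_3}\mathbb Z\cap[0,\ell]$, changes the integral of $Y_{s,t}$ by at most $\tau$.

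There are only polynomially many triples $(\sigma,s,t)$ of this discrete kind. So we can fix an $\omega$ for which none of the corresponding events of Claim \ref{cl:conc} occurs. Suppose that $g=g_\omega$ has an expanding lamination $K\subset Q$. Then $\int Y_{s,t}\,d\sigma_x\leq2\tau$ for all $x\in K$ and all $s,t$. Taking $t=T$, and then summing over $t>T$, we get
\begin{gather}
\int P\varphi_s\circ g^T\,d\sigma_x\leq2\int\varphi_s\circ g^{T+1}\,d\sigma_x+4\ell\tau,\label{eq:one}\\
\int w_s\,(V_0\circ g^T-V_T)\,d(g^{T+1}_*\sigma_x)\leq2T\tau.\label{eq:two}
\end{gather}

Now set $s=\inf_{z\in K}\int V_0\circ g^T\,d\sigma_z$, and choose $x\in K$ attaining the infimum up to $\tau$. Let $\eta=w_s\cdot g^{T+1}_*\sigma_x$. We compare $\eta$ with the measure $\int\sigma_z\,d\eta(z)$, which has the same mass. On leaf balls of radius $\delta$, the density of $g^{T+1}_*\sigma_x$ varies by a factor $1+O(\delta^\beta)$, and $w_s$ varies by $O(\delta\varepsilon^{-d-2}/\tau)$. The volumes of these balls agree up to a factor $1+O(\delta/\rho)$. The points within $\delta$ of the boundary of $g^{T+1}B_u(x,\delta)$ have mass $O(e^{-\lambda T}+\delta/\rho)$. So a choice of $k_1$, independent of $k_2$, ensures
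$$\Big\|\eta-\int\sigma_z\,d\eta(z)\Big\|\leq\tau/\ell .$$

The definition of $s$ now gives $\int(V_0\circ g^T-s)\,d\eta\geq-\tau$. By (\ref{eq:two}), $\int(s-V_T)\,d\eta\leq(2T+1)\tau$. Since $\varphi_s\leq w_s(s-V_T)+\tau$, the right side of (\ref{eq:one}) is at most $C\ell\tau$. Integrating (\ref{eq:drift}) against $g^T_*\sigma_x$, we obtain
$$s+\tau\geq\theta+s-C\ell\tau .$$
This is false for small $\rho$, because $\theta=c\rho^{1+\kappa/4}$ and $\tau=\rho^{1+\kappa/2}$. So $g_\omega$ has no expanding lamination inside $Q$.
\end{proof}

From now on we fix $f\in\mathcal R_0\cap\mathcal R_1$, the objects attached to it in Section 2, and a hyperbolic periodic orbit $O$ of index $\dim E$. The next lemma passes from uniformly expanded leaves to arbitrary disks.

\begin{lem}\label{lem:cross}
Every $\delta_0$-disk of $f$ meets $W^s(O)$.
\end{lem}

\begin{proof}
Call a disk tangent to $F$ {\em free} if it misses $W^s(O)$. Iterates and limits of free disks are free. Suppose that the compact set $\mathcal D$ of free $\delta_0$-disks is non-empty. A $\delta_0$-disk is a {\em successor} of $D$ in time $n\geq1$ if its closure lies in $f^nD$. This relation is transitive. If $D'$ is a successor of $D$, then disks near $D$ have successors near $D'$ in the same time.

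\begin{claim}\label{cl:string}
Let $z\in D_*\in\mathcal D$ and suppose that $R=\sup_{n\geq0}S_na(z)<\infty$. There are a neighborhood $\mathcal N$ of $D_*$ in $\mathcal D$ and $\delta,C_4>0$ such that the following holds for arbitrarily large $n$. Each $D\in\mathcal N$ has a successor $D'$ in time $n$ such that every point of $f^{-n}D'$ satisfies $|S_na|\leq C_4$ and is the center of a $\delta$-disk in $D$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix a small $\eta>0$. If $\mathcal N$ is small and $w$ is close to $z$, then $\cW^E_\eta(w)$ meets each $D\in\mathcal N$ at a point $y$ which is the center of a $2\delta$-disk in $D$. By ergodicity and (\ref{eq:ab}), we may choose $w$ with $S_ja(w)\to\infty$. Let $n$ be the first time with $S_na(w)>R+1$. Then $n\to\infty$ as $w\to z$.

For $j\leq n$ we have $S_jb(w)\geq-S_ja(w)\geq-R-1-\|a\|$. The dual of Lemma \ref{lem:plaque} gives $d(f^jw,f^jy)\leq C\eta e^{R-\chi j}$ for these $j$. So $|S_ja(y)-S_ja(w)|\leq1/2$ if $\eta$ is small. Thus $n$ is a hyperbolic time for $y$, and $|S_na(y)|$ is bounded independently of $n$. Lemma \ref{lem:growth} provides $D'$, and shows that $S_na$ has bounded variation on $f^{-n}D'$.
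\end{proof}

Every disk of $\mathcal D$ has a successor: apply Claim \ref{cl:string} or Lemma \ref{lem:growth} to its center. By Zorn's lemma there is a minimal non-empty compact set $\mathcal D'\subset\mathcal D$ which is closed under taking successors. The closure of the set of successors of any $D\in\mathcal D'$ is again such a set, so it equals $\mathcal D'$. We distinguish two cases.

\medskip
{\em Case 1: $\sup_nS_na(z)<\infty$ for some $z\in D_*\in\mathcal D'$.}
Take $\mathcal N$ from Claim \ref{cl:string}. By compactness there is $T_0$ such that each disk of $\mathcal D'$ has a successor in $\mathcal N$ in time at most $T_0$. Now take $n$ from the claim, much larger than $T_0$.

Starting from $D_*$, alternate these two kinds of successors any finite number of times, and pull back a point of the last disk. This gives arbitrarily long orbit segments made of blocks of lengths between $n$ and $n+T_0$. Each block starts at the center of a free $\delta$-disk. The sum of $a$ over a block is at most $C_4+T_0\|a\|$ in absolute value, so the sum of $b$ is at least $-C_4-T_0\|a\|$. By (\ref{eq:rates}), for large $n$ each block expands $F$ and contracts $E$ by a factor at least $2$.

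Passing to a limit, we get a full orbit whose closure is a hyperbolic set with stable bundle $E$, and there is a free disk through each point of this set. By the Anosov closing lemma, a recurrent point of the set is a limit of periodic points of index $\dim E$ with stable manifolds of uniform size. One of these manifolds crosses a free disk. The periodic point is homoclinically related to $O$, so the disk meets $W^s(O)$ by the $\lambda$-Lemma. This is a contradiction.

\medskip
{\em Case 2: $\sup_nS_na=\infty$ on every disk of $\mathcal D'$.}
Let $K_1$ be the union of the closed concentric half-size disks of the members of $\mathcal D'$. It is compact. Fix $L\geq n(\delta_0/2)$. For $y\in K_1$, the first $n$ with $S_na(y)>L\|a\|$ is bounded by some $T_1$, by compactness. It is a hyperbolic time larger than $L$, so $f^ny$ is the center of a successor and lies in $K_1$.

Thus $K_2=\bigcup_{j=0}^{T_1}f^jK_1$ is compact and forward invariant, and the sums $S_na$ are uniformly bounded below on it. By (\ref{eq:rates}), $F$ is uniformly expanded over $K_2$.

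Fix one half-size disk $D\subset K_1$. Let $K$ be the set of limits of sequences $y_k\in f^{n_k}D$ for which both $n_k$ and the inner distance from $y_k$ to $\partial f^{n_k}D$ tend to infinity. It is a non-empty compact invariant subset of $K_2$. Each of its points is the center of a free $\delta_0$-disk contained in $K$. So $K$ is an expanding lamination which misses $O$, contrary to Lemma \ref{lem:random}.
\end{proof}

By compactness and transversality, Lemma \ref{lem:cross} and its dual remain true for all $g$ in an open neighborhood $\mathcal V_f\subset\mathcal U$ of $f$, where $O$ now denotes the continuation. By Lemma \ref{lem:generic}(2), we may also assume that finitely many periodic orbits homoclinically related to $O$ persist in $\mathcal V_f$, and that their periods have greatest common divisor $1$.

Fix $g\in\mathcal V_f\cap\Diff^r_\mu(M)$. Lemma \ref{lem:growth} yields the following statement and its dual.
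\begin{itemize}
\item[$(*)$] A disk tangent to $F$ meets $W^s(O)$ if it contains a point at which the forward Birkhoff average of $a$ exists and is non-negative.
\end{itemize}

\begin{lem}\label{lem:basin}
The measure $\mu$ is ergodic and hyperbolic for $g$, and it is homoclinically related to $O$. Every disk as in $(*)$ meets the basin of $\mu$ in a set of positive volume in the disk.
\end{lem}

\begin{proof}
By (\ref{eq:ab}), the set where $a$ has positive Birkhoff average and the set where $b$ does both have positive volume, and they cover $M$ mod $0$. At almost every point of the first, $A^F$ is finite, so a small plaque is tangent to $F$ and lies in the Pesin unstable manifold. By $(*)$ the point is in $\Lambda^u(O)$. Dually, the second set lies in $\Lambda^s(O)$ mod $0$. Lemma \ref{lem:hhtu} gives the first assertion.

Take a compact set $\Gamma$ of positive volume in the basin of $\mu$, on which the local stable manifolds vary continuously. Let $x$ be a typical point in the support of $\mu|_\Gamma$. By the dual of $(*)$, $W^s_{\rm loc}(x)$ crosses $W^u(O)$, as close to $x$ as we wish. By $(*)$ and the $\lambda$-Lemma, an iterate of the given disk also crosses $W^s_{\rm loc}(x)$. It then crosses $W^s_{\rm loc}(x')$ for all $x'\in\Gamma$ near $x$. Absolute continuity of the stable lamination (\cite{BP}) gives the second assertion.
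\end{proof}

Let $X$ be the Borel homoclinic class of $O$, and let $J=|\det Dg|_F|$. An ergodic measure $\nu$ on $X$ has unstable bundle $F$. By Ruelle's inequality, its {\em defect}
$$\Delta(\nu)=\int\log J\,d\nu-h_\nu(g)$$
is non-negative. Since $g$ is conservative, the exponents of $\nu$ have sum zero. So the dual defect is the same number.

Consider ergodic measures $\nu_n$ on $X$ with $\Delta(\nu_n)\to0$. Pass to a subsequence such that $\nu_n\to\nu$ and, for every $R\in\mathbb N$, the restrictions of $\nu_n$ to the compact set $\{A^F\leq R\}$ converge to a measure $\nu^F_R$. These measures increase with $R$ to a measure $\nu^F\leq\nu$. By (\ref{eq:debt}) we have $g_*\nu^F\leq\nu^F$, so $\nu^F$ is invariant. Define $\nu^E$ dually.

\begin{lem}\label{lem:gibbs}
The measures $\nu^F$ and $\nu^E$ are multiples of $\mu$.
\end{lem}

\begin{proof}
We treat $\nu^F$. The main point is the following.

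\begin{claim}\label{cl:null}
If $Z$ is a Borel set with $\nu(Z)=0$, then for $\nu^F$-a.e.\ $x$ there is $\delta>0$ such that $Z$ has zero volume in $\cW^F_\delta(x)$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $R$ with $\nu^F_R\neq0$. We may assume that $\nu_n\{A^F\leq R\}>0$ for all $n$. Then $A^F$ is finite $\nu_n$-almost everywhere.

Cover $M$ by finitely many balls $B(z_i,\delta_1/5)$. By Fubini's theorem there are radii $t_{n,i}\in[\delta_1/5,2\delta_1/5]$ with $\int|d(x,z_i)-t_{n,i}|^{-1/2}d\nu_n(x)\leq C$. The balls $B(z_i,t_{n,i})$ generate a finite partition $\mathcal P_n$ of diameter less than $\delta_1$, and
\begin{equation}\label{eq:boundary}
\nu_n\{x:B(x,t)\not\subset\mathcal P_n(x)\}\leq C\sqrt t\qquad\text{for all }n\text{ and }t>0.
\end{equation}
Let $\mathcal P_n^-=\bigvee_{k\geq0}g^k\mathcal P_n$ and $\xi_n(x)=\mathcal P^-_n(x)\cap\cW^F(x)$.

For $\nu_n$-a.e.\ $x$ we have $\xi_n(x)=\mathcal P_n^-(x)\cap W^u(x)$. One inclusion is Lemma \ref{lem:plaque}. For the other, let $y$ belong to the right side. When $A^F(g^{-k}x)\leq R$, the plaque of $g^{-k}x$ contains a neighborhood of fixed size in its unstable manifold. So it contains $g^{-k}y$ for a large such $k$. Local invariance then gives $y\in\cW^F(x)$.

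Thus $\xi_n$ is a partition mod $0$. It is measurable, because its atoms are separated by $\mathcal P_n^-$ and the saturations of a countable basis of open sets, which are analytic sets. Moreover
$$g^{-L}\xi_n=\xi_n\vee\mathcal Q,\qquad\text{where }\mathcal Q=\bigvee_{j=1}^Lg^{-j}\mathcal P_n,$$
and Lemma \ref{lem:plaque} gives
\begin{equation}\label{eq:diam}
\operatorname{diam}(g^{-L}\xi_n)(y)\leq2C_1\delta_1e^{A^F(g^Ly)-\chi L}.
\end{equation}
For small $\delta$, apply (\ref{eq:boundary}) with $t=C_1\delta e^{R-\chi k}$ and sum over $k\geq0$. This gives a Borel set $G_{n,\delta}\subset\{A^F\leq R\}$ such that
$$\cW^F_\delta(x)\subset\xi_n(x)\ \text{ for }x\in G_{n,\delta},\qquad\nu_n(\{A^F\leq R\}\setminus G_{n,\delta})\leq C_R\sqrt\delta .$$
The same holds for every larger $R$. So $\xi_n$ satisfies all the hypotheses of Lemma \ref{lem:LY}.

Let $\nu_{n,x}$ be the conditional measure of $\nu_n$ on $\xi_n(x)$. Let $\lambda_{n,x}$ be the probability on $\xi_n(x)$ whose density with respect to the volume of the plaque is
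$$y\mapsto\frac1{N_n(x)}\prod_{k\geq1}\frac{J(g^{-k}x)}{J(g^{-k}y)},$$
where $N_n(x)$ is the normalizing constant. This probability depends only on the atom. Since $J$ is H\"older, the product is bounded above and below in terms of $A^F(x)$. Hence
\begin{equation}\label{eq:lower}
\lambda_{n,x}\geq c_R\,\Leb_{\cW^F_\delta(x)}\qquad\text{for }x\in G_{n,\delta}.
\end{equation}

A change of variables gives
$$-\log\lambda_{n,x}(\mathcal Q(x))=S_L(\log J)(x)+\log N_n(x)-\log N_n(g^Lx).$$
The left side is non-negative. So the coboundary on the right is bounded below, and therefore has integral zero. By Lemma \ref{lem:LY}, the integral of $-\log\nu_{n,x}(\mathcal Q(x))$ is $Lh_{\nu_n}(g)$. The mean relative entropy of $\nu_{n,x}$ with respect to $\lambda_{n,x}$ on $\mathcal Q$ is thus $L\Delta(\nu_n)$. Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\int\sum_{Q\in\mathcal Q}|\nu_{n,x}(Q)-\lambda_{n,x}(Q)|\,d\nu_n(x)\leq\sqrt{2L\Delta(\nu_n)} .
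\end{equation}

Let $H_n$ be the union of the atoms with $\nu_{n,x}\{A^F\leq R\}>0$. It contains $\{A^F\leq R\}$ mod $0$. By Lemma \ref{lem:plaque}, and since $a$ is Lipschitz, it lies in $\{A^F\leq R_1\}$ for some $R_1$ depending only on $R$.

Let $\psi:M\to[0,1]$ be continuous and let $R'\in\mathbb N$. By (\ref{eq:diam}), the oscillation of $\psi$ on the atoms of $g^{-L}\xi_n$ which meet $\{A^F\circ g^L\leq R'\}$ is at most some $o_L$, where $o_L\to0$ as $L\to\infty$, uniformly in $n$. Comparing the two measures atom by atom and using (\ref{eq:pinsker}), we get
$$\int_{H_n}\lambda_{n,x}(\psi)\,d\nu_n\leq\nu_n(\psi)+o_L+\nu_n\big(H_n\cap\{A^F\circ g^L>R'\}\big)+\sqrt{2L\Delta(\nu_n)} .$$
By invariance, the third term is at most $\nu_n\{R'<A^F\leq R_1+L\|a\|\}$. Its upper limit in $n$ is at most $\nu^F(M)-\nu^F_{R'}(M)$, whatever $L$ is.

Let $\eta_\delta$ be a limit point of $\nu_n|_{G_{n,\delta}}$. The integral of $\psi$ over $\cW^F_\delta(x)$ is lower semicontinuous in $x$. Use (\ref{eq:lower}) and let $n$, $L$, $R'$ tend to infinity in this order. We obtain
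$$c_R\int\Leb_{\cW^F_\delta(x)}\,d\eta_\delta(x)\leq\nu .$$
So $Z$ has zero volume in $\cW^F_\delta(x)$ for $\eta_\delta$-a.e.\ $x$. Finally, $\eta_\delta\leq\nu^F_R$ and their masses differ by at most $C_R\sqrt\delta$. Letting $\delta\to0$ and then $R\to\infty$ proves the claim.
\end{proof}

Let $Z$ be the complement of the set of points whose forward and backward empirical measures converge to a common limit. For $\nu^F$-a.e.\ $x$ we have $x\notin Z$ and $A^F(x)<\infty$. So the Birkhoff average of $a$ at $x$ is non-negative, and small plaques at $x$ are disks as in $(*)$.

By Claim \ref{cl:null} and Lemma \ref{lem:basin}, such a plaque contains a point $y\notin Z$ in the basin of $\mu$. The backward orbits of $x$ and $y$ are asymptotic, so the empirical measures of $x$ converge to $\mu$. Hence almost every ergodic component of $\nu^F$ is $\mu$.
\end{proof}

So far $\nu^F$ and $\nu^E$ might carry only a part of the mass of $\nu$. The inequality $a+b>0$ rules this out.

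\begin{lem}\label{lem:tight}
For every $\eta>0$ there are $R,\Delta_0>0$ such that each ergodic measure on $X$ with defect less than $\Delta_0$ gives mass less than $\eta$ to $\{\max(A^F,A^E)>R\}$.
\end{lem}

\begin{proof}
Arguing by contradiction, it suffices to show that $\nu^F$ and $\nu^E$ have mass $1$ for every sequence $\nu_n$ as above. We first check that
\begin{equation}\label{eq:neutral}
\int_{\{A^F>R\}}a\circ g^{-1}\,d\nu_n\leq0 .
\end{equation}
If $A^F=\infty$ almost everywhere, this follows from Birkhoff's theorem. Otherwise $v=\max\{A^F-R,0\}$ is finite almost everywhere, and (\ref{eq:debt}) gives
$$v\circ g-v\leq-a\cdot1_{\{A^F\circ g>R\}}.$$
The left side is a bounded coboundary, so its integral is zero. This proves (\ref{eq:neutral}).

Let $n\to\infty$ and then $R\to\infty$, and do the same for the dual. We get
$$\int a\,d(\nu-\nu^F)\leq0,\qquad\int b\,d(\nu-\nu^E)\leq0 .$$
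By Lemma \ref{lem:gibbs}, $\nu^F=s\mu$ and $\nu^E=t\mu$. By symmetry we may assume that $s\leq t$. Adding the two inequalities gives
$$\int(a+b)\,d(\nu-t\mu)+(t-s)\int a\,d\mu\leq0 .$$
Since $\nu-t\mu\geq0$, (\ref{eq:ab}) forces $\nu=t\mu$ and $s=t=1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The union of the sets $\mathcal V_f$, $f\in\mathcal R_0\cap\mathcal R_1$, is open and dense in $\DS^1_\mu(M)$. By Lemma \ref{lem:avila}, its $C^r$ elements form a $C^1$-open and $C^1$-dense subset of $\DS^r_\mu(M)$. Let $g$ be one of them. We apply Lemma \ref{lem:BCS} to the class $X$ above and to $\phi=-\log J$.

The class has period $1$ by the choice of $\mathcal V_f$, and it carries $\mu$ by Lemma \ref{lem:basin}. For ergodic $\nu$ on $X$ we have $h_\nu(g)+\int\phi\,d\nu=-\Delta(\nu)\leq0$. By Pesin's formula, $p_X=0$ and $\mu$ attains it.

Given $\epsilon>0$, choose $\eta\in(0,1)$ with $\eta\max\{\|a\|,\|b\|\}\leq\epsilon$. Take $R,\Delta_0$ from Lemma \ref{lem:tight} for $\eta/4$. Let $\Gamma$ be the set of points which, for every $n\geq0$, visit $\{\max(A^F,A^E)>R\}$ with frequency at most $\eta$ in each of the time intervals $[0,n]$ and $[-n,0]$. By the maximal ergodic inequality, $\nu(\Gamma)\geq1/2$ for every ergodic $\nu$ on $X$ with $\Delta(\nu)<\Delta_0$.

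Let $x\in\Gamma$. Every $n\in\mathbb Z$ is within $\eta(|n|+1)$ of a time at which both $A^F$ and $A^E$ are at most $R$. By (\ref{eq:debt}) and its dual,
$$A^F(g^nx),\ A^E(g^nx)\leq R+\epsilon(|n|+1).$$
On the other hand, (\ref{eq:rates}) gives
$$\|Dg^{-k}|_{F(y)}\|\leq Ce^{A^F(y)-\chi k},\qquad\|Dg^k|_{E(y)}\|\leq Ce^{A^E(y)-\chi k}$$
for all $y\in M$ and $k\geq0$. So $\Gamma$ is a $(\chi,\epsilon)$-Pesin block, and $\chi$ does not depend on $\epsilon$. Lemma \ref{lem:BCS} now gives all the conclusions of Theorem A for $(g,\mu)$.
\end{proof}

\end{document}
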